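\documentclass[leqno,12pt]{article}

\usepackage{amsmath,amsthm,amssymb}

\makeatletter
\@addtoreset{equation}{section}
\makeatother
\renewcommand{\theequation}{\thesection.\arabic{equation}}

\newtheorem{lemma}{LEMMA}[section]
\newtheorem{proposition}[lemma]{PROPOSITION}
\newtheorem{corollary}[lemma]{COROLLARY}
\newtheorem{theorem}[lemma]{THEOREM}

\newenvironment{knownresult}[1][THEOREM]{\begin{trivlist}
\item[\hskip \labelsep {\bfseries #1.}] \itshape}{\end{trivlist}}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\ve}{\varepsilon}
\newcommand{\vp}{\varphi}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\im}{\operatorname{Im}}

\title{The critical size of the radii in\\ Littlewood's one-circle problem}
\author{Claude}
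\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A function $f$ on the unit disc has the one-circle property if its value at each point $x$ is its mean over one circle centered at $x$, of radius $r(x)\le 1-|x|$. Littlewood asked whether a bounded continuous function with this property is harmonic. Hansen and Nadirashvili used champagne subregions to show that it need not be.

We prove that, under a restriction $r(x)\ge c(1-|x|)^\alpha$ with $\alpha\ge1$, the answer is affirmative if and only if $\alpha=1$. For $\alpha=1$, no continuity of $f$ or $r$ is needed. For $\alpha>1$, there is a counterexample in which both $f$ and $r$ are infinitely differentiable.

The positive result rests on a criterion for two families of circles to overlap in positive area, and it has a version for arbitrary bounded open sets in the plane. The counterexample uses a hierarchy of unavoidable bubbles.
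\end{abstract}

\section{Introduction and main theorem}

Let $U$ be the open unit disc in $\R^2$ (other open sets appear only in Section~\ref{general}), and let $\rho(x)$ be the distance from $x$ to $\partial U$. We write $B(x,t)$ for the open disc and $S(x,t)$ for the circle with center $x$ and radius $t$. Normalized arc length on $S(x,t)$ is denoted by $\sigma_{x,t}$. A \emph{radius function} is a function $r$ on $U$ with $0<r\le\rho$.\footnote{We also require $r(0)<1$, so that $S(x,r(x))$ has at most one point outside $U$.} A bounded Borel function $f$ on $U$ is \emph{$r$-median} if
$$
f(x)=\sigma_{x,r(x)}(f)\qquad\mbox{for every }x\in U .
$$

By a classical theorem of Volterra and Kellogg, an $r$-median function which extends continuously to $\overline U$ is harmonic. Littlewood \cite{Li} asked whether it suffices that $f$ be bounded and continuous on $U$, and he asked the same for means over discs (see \cite[Problem 3.8]{HL} and the survey \cite{Ku}). Hansen and Nadirashvili \cite{HN1,HN2} answered both questions.

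\begin{knownresult}[THEOREM A]
Let $f$ be bounded and continuous on $U$. If, for every $x\in U$, the value $f(x)$ is the mean of $f$ over some disc $B(x,t)\subset U$, then $f$ is harmonic.
\end{knownresult}

\begin{knownresult}[THEOREM B]
There is a bounded continuous function on $U$ which is $r$-median for some radius function $r$, but not harmonic.
\end{knownresult}

Theorem B, whose proof was simplified in \cite{H}, depends on \emph{champagne subregions}. In the plane, a family of small closed discs, the bubbles, can be unavoidable for Brownian motion although the sum of their radii is arbitrarily small. A random walk on circles can therefore be caught by bubbles, and the circles centered in these bubbles fill only a small area. The possible size of unavoidable bubbles has since been studied in \cite{Ak,GG,Pr}, and by Hansen and Netuka in \cite{HNe1,HNe2}.

Catching the walk requires very short steps. This raises the question whether a lower bound for $r$ restores harmonicity, and which bound is needed. For means over discs, $r\ge\ve\rho$ is a classical hypothesis going back to the work of Baxter \cite{Ba1} and Veech \cite{Ve}. For circles, the positive results known to us assume regularity of $r$ \cite{He,Ba2}, or information on the boundary behavior of $f$ \cite{Fe,BD}, or they replace circles by shells \cite{HN3}. Our main result gives the exact answer in the scale of powers of $\rho$.

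\begin{theorem}\label{main}
For every $\alpha\ge1$, the following statements are equivalent.
\begin{itemize}
\item[\rm(i)] If $r$ is a radius function with $\inf r/\rho^\alpha>0$, then every bounded continuous $r$-median function is harmonic.
\item[\rm(ii)] $\alpha=1$.
\end{itemize}
\end{theorem}

Both implications hold in a stronger form.

\begin{theorem}\label{positive}
Let $\ve>0$ and let $r$ be a Borel measurable radius function with $r\ge\ve\rho$. Then every bounded Borel $r$-median function is harmonic.
\end{theorem}

\begin{theorem}\label{negative}
There exist $c>0$ and $r,f\in C^\infty(U)$ such that
\begin{equation}\label{rbound}
c\,\rho\,\exp\Bigl(-\bigl(\log\tfrac1\rho\bigr)^{0.96}\Bigr)\le r\le\tfrac12\rho ,
\end{equation}
and $f$ is bounded and $r$-median, but not harmonic.
\end{theorem}

So smoothness of $f$ and $r$ does not force harmonicity, whereas a linear lower bound for $r$ does, without any smoothness. We do not determine what happens between $\ve\rho$ and the lower bound in (\ref{rbound}), and we do not claim that the exponent $0.96$ is optimal.

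Theorem \ref{negative} shows that (i) fails for $\alpha>1$. To deduce (i) for $\alpha=1$ from Theorem \ref{positive}, let $f$ be continuous and $r\ge\ve\rho$. Replace $r(x)$ by the smallest $t\ge\ve\rho(x)$ with $\sigma_{x,t}(f)=f(x)$. The new radius function is lower semicontinuous on $U\setminus\{0\}$, hence Borel measurable.

The difficulty in Theorem \ref{positive} is that two crossing circles have only two common points, so two walks on circles might live on disjoint sets. We prove that this is impossible once the centers have absolutely continuous distributions (Section \ref{criterion}). The proof uses the theorems of Bourgain and of Guth, Wang and Zhang recalled in Section \ref{means}, and a count of triples of points on circles in the spirit of Marstrand \cite{Ma}. That local smoothing controls unions of circles is an idea of Wolff \cite{Wo}. In Section \ref{large} we combine the criterion with Brownian motion; the reduction to a zero-one law follows the tradition of \cite{Ve,He,Ba2}.

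Sections \ref{bubbles} and \ref{small} contain the counterexample. The alternation between catching the walk in bubbles and sending it to a thin set comes from \cite{HN2}. Each such round squares the number of bubbles needed. Our new device is a system of layers in which the count can be restarted, and this keeps the bubbles large. Section \ref{general} treats arbitrary bounded open sets.

\section{Estimates for circular means}\label{means}

We identify the circle $S(x,t)$ with the point $(x,t)\in\R^2\times(0,\infty)$. For a finite measure $\pi$ on the set of circles, let $\pi^\bullet$ be the distribution of the centers and
$$
\pi^\circ:=\int\sigma_{x,t}\,d\pi(x,t).
$$
Absolutely continuous measures are identified with their densities. Let $I$ be a compact interval in $(0,\infty)$. Constants $C,c>0$ may depend on $I$ and may change from line to line. Let $Q_\lambda$, $\lambda=1,2,4,\dots$, be smooth Littlewood--Paley projections with sum the identity, where $Q_1$ localizes to $|\xi|\le2$ and the others to $\lambda/2\le|\xi|\le2\lambda$.

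We use the following results, from \cite{Bo} and \cite{GWZ} respectively.

\begin{knownresult}[THEOREM C]
For $p>2$ and continuous $\vp$ with compact support in $\R^2$,
$\|\sup_{t>0}\sigma_{\cdot,t}(|\vp|)\|_p\le C_p\|\vp\|_p$.
\end{knownresult}

\begin{knownresult}[THEOREM D]
Let $\eta>0$ and $\lambda\ge1$. If the Fourier transform of $\vp\in L^4(\R^2)$ is supported in $\{\lambda/2\le|\xi|\le2\lambda\}$, then
$\|e^{\pm it\sqrt{-\Delta}}\vp\|_{L^4(\R^2\times I)}\le C_\eta\lambda^\eta\|\vp\|_4$.
\end{knownresult}

We fix $s:=0.245<1/4$. Let $u(x,t):=\sigma_{x,t}(Q_\lambda\vp)$. Then, for every derivative $\partial^\beta$ in the variables $(x,t)$,
\begin{equation}\label{gain}
\Bigl\|\sup_{t\in I}|\partial^\beta u(\cdot,t)|\Bigr\|_4\le C_\beta\,\lambda^{|\beta|-s}\,\|Q_\lambda\vp\|_4 .
\end{equation}
This is a standard consequence of Theorem D (cf.\ \cite{MSS}). The case $\lambda=1$ is trivial. For $\lambda\ge2$, the multiplier of the circular mean is $J_0(t|\xi|)$. By the asymptotic expansion of $J_0$, the multiplier of $\partial^\beta u$ is, up to a remainder of arbitrarily low order, a finite sum of terms $b(t)m(\xi)e^{\pm it|\xi|}$. Here $b$ is bounded on $I$, and $m$ is smooth and homogeneous of degree at most $|\beta|-1/2$. Hence $\|\partial^\beta u\|_{L^4(\R^2\times I)}\le C\lambda^{|\beta|-1/2+\eta}\|Q_\lambda\vp\|_4$. The inequality $\sup_I|w|^4\le C\int_I(|w|^4+|w|^3|w'|)$ now gives (\ref{gain}).

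Let $E_\gamma(\mu):=\iint|x-y|^{-\gamma}\,d\mu(x)\,d\mu(y)$.

\begin{lemma}\label{steps}
Let $\pi$ be a measure of mass at most $1$ on $\R^2\times I$.
\begin{itemize}
\item[\rm(a)] $E_{1/2}(\pi^\circ)\le C$.
\item[\rm(b)] $E_{5/4}(\pi^\circ)\le C(1+E_{1/2}(\pi^\bullet))$.
\item[\rm(c)] $\|Q_\lambda\pi^\circ\|_{4/3}\le C\,E_{5/4}(\pi^\bullet)^{1/4}\,\lambda^{-1/20}$.
\item[\rm(d)] If $\pi^\bullet$ has a density bounded by $M$, then $\pi^\circ\in L^q$ for $1\le q<2$, and $\|Q_\lambda\pi^\circ\|_{4/3}\le CM^{1/4}\lambda^{-s}$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) The integrals $\int|z-y|^{-1/2}\,d\sigma_{x,t}(y)$ are uniformly bounded.

(b) The mean of $|\widehat{\pi^\circ}|^2$ over the circle $|\xi|=\tau$ is
$$
\iint J_0(t\tau)\,J_0(t'\tau)\,J_0(|x-x'|\tau)\,d\pi(x,t)\,d\pi(x',t').
$$
Since $|J_0(u)|\le\min\{1,u^{-1/2}\}$, this is at most $\min\{1,CE_{1/2}(\pi^\bullet)\tau^{-3/2}\}$. The energy $E_{5/4}(\pi^\circ)$ is a constant times the integral of this mean against $\tau^{1/4}\,d\tau$.

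(c) Let $\vp$ be a Schwartz function and $w:=\sup_{t\in I}|\sigma_{\cdot,t}(Q_\lambda\vp)|$. Choose a Schwartz function $\psi$ with $\hat\psi=1$ on $|\xi|\le2$, and put $\psi_\lambda:=\lambda^2|\psi(\lambda\,\cdot)|$. Then $w\le w*\psi_\lambda$, and we may take $\psi$ to be even. By (\ref{gain}),
$$
|\pi^\circ(Q_\lambda\vp)|\le\int w\,d\pi^\bullet\le\|w\|_4\,\|\psi_\lambda*\pi^\bullet\|_{4/3}\le C\lambda^{-s}\|\vp\|_4\,\|\psi_\lambda*\pi^\bullet\|_{4/3}.
$$
We have $\|\psi_\lambda*\pi^\bullet\|_1\le C$. Since $\psi_\lambda*\psi_\lambda(x)\le C\lambda^{3/4}|x|^{-5/4}$, we also have $\|\psi_\lambda*\pi^\bullet\|_2^2\le C\lambda^{3/4}E_{5/4}(\pi^\bullet)$. By H\"older's inequality, $\|\psi_\lambda*\pi^\bullet\|_{4/3}\le C\lambda^{3/16}E_{5/4}(\pi^\bullet)^{1/4}$. Finally, $s-3/16>1/20$.

(d) We have $\|\pi^\bullet\|_q\le M^{1-1/q}$. The two assertions follow by duality from Theorem C and from (\ref{gain}).
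\end{proof}

Given a Borel radius function $r$, the \emph{$r$-walk} is the Markov chain
$$
X_{k+1}=X_k+r(X_k)e^{i\theta_k},
$$
where the angles $\theta_k$ are independent and uniformly distributed. Its transition operator is $Pf(x):=\sigma_{x,r(x)}(f)$. The same definitions apply in any planar open set.

\begin{corollary}\label{three}
Let $L\subset\R^2$ be compact. For any $r$-walk and any $k\ge3$, the law of $X_k$ on the event
$$
\{(X_j,r(X_j))\in L\times I\ \mbox{ for }\ j=k-3,\,k-2,\,k-1\}
$$
belongs to a compact subset of $L^1(\R^2)$ depending only on $L$ and $I$.
\end{corollary}

\begin{proof}
Let $\pi_j$ be the law of $(X_j,r(X_j))$ on the event that the stated condition holds at the times $k-3,\dots,j$. Then $\pi_{j+1}^\bullet\le\pi_j^\circ$. Applying (a), (b) and (c) in turn, we get $\|Q_\lambda\pi_{k-1}^\circ\|_{4/3}\le C\lambda^{-1/20}$. The supports lie in a fixed compact set, so the Fr\'echet--Kolmogorov theorem applies.
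\end{proof}

\begin{corollary}\label{smooth}
If $r\in C^\infty(U)$ and $0<r<\rho$, then every bounded Borel $r$-median function $f$ is infinitely differentiable.
\end{corollary}

\begin{proof}
Suppose that, for some $\gamma\ge0$, we have $\|Q_\lambda(\psi f)\|_4=O(\lambda^{-\gamma})$ for all $\psi\in C_c^\infty(U)$. This is true for $\gamma=0$. Given $\psi$, choose $\psi'\in C_c^\infty(U)$ which equals $1$ on all circles $S(x,r(x))$ with $x\in\supp\psi$. By Lemma \ref{steps}(d) and duality,
$$
\psi f=\psi P(\psi'f)=\sum\nolimits_\lambda w_\lambda,\qquad w_\lambda:=\psi\,PQ_\lambda(\psi'f),
$$
in the sense of distributions. By (\ref{gain}) and the chain rule, $\|\partial^\beta w_\lambda\|_4\le C_\beta\lambda^{|\beta|-s-\gamma}$ for every $\beta$. Thus $\|Q_{\lambda'}w_\lambda\|_4\le C_k\min\{1,(\lambda/\lambda')^k\}\lambda^{-s-\gamma}$ for every $k$. Summing over $\lambda$, we obtain our assumption with $\gamma+s$ in place of $\gamma$.

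By induction, $f$ agrees almost everywhere with a smooth function $\tilde f$. By Corollary \ref{three}, $f=P^3f=P^3\tilde f$ everywhere, and $P^3\tilde f$ is smooth.
\end{proof}

\section{A criterion for overlapping families of circles}\label{criterion}

Two circles \emph{cross} if they have exactly two common points. This is an open condition.

\begin{proposition}\label{cross}
Let $\pi$ and $\pi'$ be finite measures on the set of circles such that $\pi^\bullet$ and $\pi'^\bullet$ are absolutely continuous. If a circle in $\supp\pi$ crosses a circle in $\supp\pi'$, then $\pi^\circ$ and $\pi'^\circ$ are not mutually singular.
\end{proposition}

\begin{proof}
After restricting and normalizing, we may assume the following. Both $\pi$ and $\pi'$ are probability measures with compact support, and their centers have bounded densities. Every circle in $\supp\pi$ crosses every circle in $\supp\pi'$, in two points at distance at least $d_0>0$. Constants may now depend on $\pi$ and $\pi'$.

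Let $g:=\pi^\circ$, $g':=\pi'^\circ$ and $G:=g+g'$, and suppose that $gg'=0$ almost everywhere. For a function $w\ge0$, let $w_\delta$ be its Poisson integral in the upper half-space of $\R^3$ at height $\delta$. By Harnack's inequality, $w_\delta$ changes at most by a constant factor on discs of radius $10\delta$. Lemma \ref{steps}(d) gives $\|G(\cdot+y)-G\|_{4/3}\le C|y|^s$. Hence
\begin{equation}\label{Greg}
\|G-G_\delta\|_{4/3}\le C\delta^s\qquad\mbox{and}\qquad G\in L^{15/8}.
\end{equation}
Let $\Gamma,\Gamma',\Gamma''$ be independent random circles with laws $\pi,\pi',\pi'$. Let $\kappa(E)$ be the expected number of points of $\Gamma\cap\Gamma'$ in $E$.

\smallskip
\emph{Step 1. The measure $\kappa$ is singular.} Let $\delta$ be small. A circle in our families which meets $B(z,2\delta)$ gives mass at least $c\delta$ to $B(z,3\delta)$. So $\Gamma$ meets $B(z,2\delta)$ with probability at most $C\delta g_\delta(z)$, and similarly for $\Gamma'$. Therefore
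\begin{equation}\label{kappa}
\kappa(B(z,2\delta))\le C\delta^2g_\delta(z)g'_\delta(z)\le C\delta^2G_\delta(z)^2 .
\end{equation}
As $\delta\to0$, we have $g_\delta g'_\delta\to gg'=0$ almost everywhere. Thus $\kappa$ is singular, and its density is infinite $\kappa$-almost everywhere. By (\ref{kappa}),
\begin{equation}\label{blow}
\lim\nolimits_{\delta\to0}G_\delta=\infty\qquad\kappa\mbox{-almost everywhere}.
\end{equation}

\emph{Step 2. Let $K:=\delta^{-12/25}$. Then $\kappa(\{G_\delta\le K\})\to0$ as $\delta\to0$.}

For $j\ge0$, put $\delta_j:=2^{-j}\delta$ and $D_j:=(|G-G_{\delta_{j+1}}|)_{\delta_{j+1}}$. By the semigroup property and (\ref{Greg}),
$$
|G_{\delta_j}-G_{\delta_{j+1}}|\le D_j,\qquad\|D_j\|_{4/3}\le C\delta_j^s .
$$
Let $E_j$ be the set of points with $G_\delta\le K$ at which $j$ is the first index satisfying $D_j>2^{-j/10}K$. By (\ref{blow}), the sets $E_j$ cover $\kappa$-almost all of $\{G_\delta\le K\}$.

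On $E_j$ we have $G_{\delta_j}\le CK$. Consider the squares of the grid of mesh $\delta_j$ which meet $E_j$. By (\ref{kappa}), the $\kappa$-measure of each of them is at most $CK^2$ times its area. Moreover, $D_j\ge c\,2^{-j/10}K$ on each of them. Chebyshev's inequality gives
$$
\kappa(E_j)\le CK^2\,(2^{-j/10}K)^{-4/3}\,\delta_j^{4s/3}=C\,\delta^{1/150}\,2^{-4j(s-1/10)/3}.
$$
Summation over $j$ finishes this step.

\smallskip
\emph{Step 3. The crossing points lie in few squares.} Let $\mathcal Q$ be the set of squares of the grid of mesh $\delta$ which meet $\{G_\delta>K\}$. Let $Z$ be the union of the discs of radius $3\delta$ about their centers. Then $G_\delta\ge cK$ on $Z$. By (\ref{Greg}),
\begin{equation}\label{count}
|Z|\le CK^{-15/8}=C\delta^{0.9},\qquad\#\mathcal Q\le C\delta^{-1.1}.
\end{equation}
Let $n(\Gamma)$ be the number of squares in $\mathcal Q$ meeting $\Gamma$. By H\"older's inequality,
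$$
\EE\,n(\Gamma)\le C\delta^{-1}\int_Zg\le C\delta^{-1}|Z|^{7/15}\le C\delta^{-0.58}.
$$
Together with Step 2, this shows that the following event has probability tending to $1$ as $\delta\to0$:
\begin{itemize}
\item[$(*)$] $n(\Gamma)\le\delta^{-0.6}$, and all points of $\Gamma\cap\Gamma'$ and $\Gamma\cap\Gamma''$ lie in squares of $\mathcal Q$.
\end{itemize}

\emph{Step 4. A contradiction.} Suppose that $|z_1-z_2|\ge d$ and that a circle of our families passes within distance $\eta\le1$ of both points. Then its center lies within $C\eta/d$ of their perpendicular bisector. Since the centers have bounded densities and bounded supports, this has two consequences.
\begin{itemize}
\item[(A)] If $|z_1-z_2|\ge d_0$, then $\Gamma'$ passes within $\eta$ of both points with probability at most $C\eta$.
\item[(B)] Let $z_1,z_2,z_3$ lie on a circle of $\supp\pi$ and have mutual distances at least $\beta$. Then $\Gamma$ passes within $2\delta$ of all three with probability at most $C_\beta\delta^2$.
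\end{itemize}
For (B), note that the sine of the angle between two of the bisectors is at least $c\beta$, by the law of sines.

Write $\Gamma\cap\Gamma'=\{z_1,z_2\}$ and let $\beta<d_0/4$. If both points of $\Gamma\cap\Gamma''$ are within $\beta$ of $\{z_1,z_2\}$, then $\Gamma''$ passes within $\beta$ of $z_1$ and of $z_2$. By (A), we may fix $\beta$, independently of $\delta$, so that this has probability at most $1/2$.

So, for small $\delta$, with probability at least $1/3$ the event $(*)$ occurs and we can write $\Gamma\cap\Gamma''=\{z_3,z_4\}$ with $z_1,z_2,z_3$ at mutual distances at least $\beta$. We bound this probability from above by summing over the squares $q_1,\dots,q_4\in\mathcal Q$ which contain $z_1,\dots,z_4$.

There are at most $(\#\mathcal Q)^3$ possible triples $(q_1,q_2,q_3)$. By (B), the circle $\Gamma$ meets all squares of such a triple with probability at most $C\delta^2$. Given $\Gamma$, there are at most $\delta^{-0.6}$ choices for $q_4$. Given $\Gamma$ and the four squares, (A) shows that $\Gamma'$ meets $q_1,q_2$ and $\Gamma''$ meets $q_3,q_4$ with probability at most $C\delta^2$. By (\ref{count}),
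$$
\tfrac13\le C\,\delta^{-3.3}\cdot\delta^2\cdot\delta^{-0.6}\cdot\delta^2=C\delta^{0.1}.
$$
This is false for small $\delta$.
\end{proof}

\section{Result for radii comparable to $\rho$}\label{large}

We start with two elementary estimates. Let $0<t\le\rho(x)$. Since $\rho$ is concave and $|\nabla\rho|=1$, we have $\Delta\sqrt\rho\le-\frac14\rho^{-3/2}$. Moreover, $\rho\le2\rho(x)$ on $B(x,t)$. Hence
\begin{equation}\label{drift}
\sigma_{x,t}(\sqrt\rho)\le\Bigl(1-\frac{t^2}{50\rho(x)^2}\Bigr)\sqrt{\rho(x)} .
\end{equation}
Next, if $\rho(x)\le1/4$, then
\begin{equation}\label{cap}
\sigma_{x,t}(\{\rho\le\tau\rho(x)\})\le C\sqrt\tau\qquad(\tau>0).
\end{equation}
Indeed, let $\tau\le1/2$. The set in question misses the circle unless $t\ge\rho(x)/2$. If $z\in S(x,t)$ and $\theta$ is the angle between $z-x$ and $x$, then $2\rho(z)\ge1-|z|^2\ge2|x|t(1-\cos\theta)$. This proves (\ref{cap}).

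In the rest of this section, $r$ and $f$ are as in Theorem \ref{positive}, and we may assume $\ve<1$. For the $r$-walk $(X_k)$, the sequence $f(X_k)$ is a bounded martingale. Let $F$ be its limit and
$$
v(x):=\EE_x(F-f(x))^2 .
$$
By the Markov property, $v(X_k)$ is the conditional variance of $F$ given $X_0,\dots,X_k$. Thus
\begin{equation}\label{var}
\EE_x(f(X_k)-f(x))^2\le v(x),\qquad v(X_k)\to0\ \mbox{ almost surely}.
\end{equation}

\begin{proposition}\label{close}
Let $K\ge1$ and $x_i,y_i\in U$ be such that $\rho(x_i)\to0$,
$$
K^{-1}\le\rho(y_i)/\rho(x_i)\le K\qquad\mbox{and}\qquad|x_i-y_i|\le2K\rho(x_i).
$$
If $v(x_i)\to0$ and $v(y_i)\to0$, then $f(x_i)-f(y_i)\to0$.
\end{proposition}

\begin{proof}
Suppose that $|f(x_i)-f(y_i)|\ge2\eta>0$ along a subsequence. For each $i$, apply a similarity which takes $x_i$ to $(0,1)$ and the nearest point of $\partial U$ to the origin. The discs then converge to the upper half-plane $H$, and $\rho$ converges to $\im z$ locally uniformly on $H$.

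In these coordinates, let $\pi_{i,k}$ be the law of $(X_k,r(X_k))$ for the walk starting at $x_i$. Define $\pi'_{i,k}$ in the same way for $y_i$. By (\ref{cap}), for each $k$ these laws are tight in $H\times(0,\infty)$ as $i\to\infty$. Along a further subsequence they converge weakly, for all $k$, to probability measures $\pi_k$ and $\pi_k'$. The limits are supported by circles $(x,t)$ with
\begin{equation}\label{ratio}
\ve\im x\le t\le\im x,
\end{equation}
and $\pi_{k+1}^\bullet=\pi_k^\circ$, $\pi_{k+1}'^\bullet=\pi_k'^\circ$.

Let $k\ge3$. By tightness and Corollary \ref{three}, for every $\delta>0$ and all large $i$, the measure $\pi_{i,k}^\bullet$ lies within total variation distance $\delta$ of a compact subset of $L^1$ which does not depend on $i$. Hence $\pi_{i,k}^\bullet\to\pi_k^\bullet$ in total variation, and $\pi_k^\bullet$ is absolutely continuous. The same holds for $\pi'_k$.

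By (\ref{var}), the set $\{|f-f(x_i)|<\eta\}$ has $\pi_{i,k}^\bullet$-measure tending to $1$ and $\pi_{i,l}'^\bullet$-measure tending to $0$. So $\pi_k^\bullet$ and $\pi_l'^\bullet$ are mutually singular for all $k,l\ge3$. Put
$$
\A:=\bigcup\nolimits_{k\ge3}\supp\pi_k,\qquad\A':=\bigcup\nolimits_{k\ge3}\supp\pi'_k,
$$
with supports taken in $H\times(0,\infty)$. These non-empty families have two properties.
\begin{itemize}
\item[(1)] No circle of $\A$ crosses a circle of $\A'$.
\item[(2)] Every point of $H$ on a circle of one of the families is the center of a circle of the same family.
\end{itemize}
Property (1) follows from Proposition \ref{cross}. For (2), a point $z\in H$ on a circle of $\supp\pi_k$ lies in the support of $\pi_k^\circ=\pi_{k+1}^\bullet$. By (\ref{ratio}) and compactness, $(z,t)\in\supp\pi_{k+1}$ for some $t$.

We show that (1), (2) and (\ref{ratio}) are incompatible. By (2), from a center at height $h$ we can pass to a center at any height in $[(1-\ve)h,(1+\ve)h]$. So both families have centers on the line $\im z=1$, which we identify with $\R$. Let $t^*\le1$ be the supremum of the radii of the circles of $\A\cup\A'$ centered on this line. Choose one of them, $(x,t)$, with $t>t^*/2$. By symmetry we may assume that it belongs to $\A$.

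Using (2), we can move along the line in either direction through centers of $\A'$, by steps of length at least $\ve$. Moving first to the left and then to the right, we find $(x',t')\in\A'$ with
$$
x'\le x-t<x'+t' .
$$
The two circles do not cross, so $x'+t'\ge x+t$. Hence $t'\ge2t>t^*$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{positive}]
Fix a disc $B(x_0,t_0)$ with closure in $U$. Let $W$ be Brownian motion starting at $x_0$, and let $\zeta$ be its exit time from $U$. Put $T_0:=0$, and let $T_{k+1}$ be the first exit time from $B(W_{T_k},r(W_{T_k}))$ after $T_k$. Then $X_k:=W_{T_k}$ is an $r$-walk and $T_k<\zeta$. By (\ref{drift}), $\rho(X_k)\to0$, so $T_k\uparrow\zeta$.

Starting instead at the exit time from $B(x_0,t_0)$, and using the same Brownian path, we get a second $r$-walk $(Y_k)$. Let $F:=\lim f(X_k)$ and $F':=\lim f(Y_k)$. Then
$$
\EE F=f(x_0),\qquad\EE F'=\sigma_{x_0,t_0}(f).
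$$
It suffices to prove that $F=F'$ almost surely, for then $f$ has the mean value property for all circles.

For small $h>0$, let $\tau_h$ be the first time at which $\rho(W)=h$. Put $X^h:=X_k$ if $T_k<\tau_h\le T_{k+1}$, and define $Y^h$ in the same way. Then
\begin{equation}\label{Xh}
\rho(X^h)>h,\qquad|X^h-W_{\tau_h}|\le\rho(X^h).
\end{equation}
As $h\to0$, the index $k$ tends to infinity. So $\rho(X^h)\to0$, $f(X^h)\to F$ and $v(X^h)\to0$ almost surely. The same holds for $Y^h$, with $F'$ in place of $F$.

Since $\rho$ is concave, a step during which $W$ reaches $\{\rho=h\}$ ends in $\{\rho\le2h\}$ with conditional probability at least $1/2$. By (\ref{cap}), if $\rho(X_k)\le1/4$, the conditional probability of $T_k<\tau_h\le T_{k+1}$, given the path up to time $T_k$, is at most $C(h/\rho(X_k))^{1/2}$.

By (\ref{drift}), $P^k\sqrt\rho\le(1-\ve^2/50)^k\sqrt\rho$. Applying this at the first visit to a set $\{\tau<\rho\le2\tau\}$, we see that the expected number of visits to that set is at most a constant $C_\ve$. Summing over $\tau=2^jKh$, $j\ge0$, we obtain
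$$
\PP\bigl(Kh<\rho(X^h)\le1/4\bigr)\le C_\ve K^{-1/2},
$$
and likewise for $Y^h$. By Fatou's lemma, with probability at least $1-2C_\ve K^{-1/2}$, there are infinitely many $h$ of the form $2^{-i}$ for which $\rho(X^h)\le Kh$ and $\rho(Y^h)\le Kh$. On this event, (\ref{Xh}) and Proposition \ref{close} show that $F=F'$ almost surely. Letting $K\to\infty$ finishes the proof.
\end{proof}

\section{Layers, bubbles and shells}\label{bubbles}

We shall construct a walk which remembers a color, $0$ or $1$, forever. The disc is divided into layers of alternating colors. In a layer of the wrong color, the walk has to stay in a thin shell to keep its memory. A run of $m$ landings in layers of the wrong color calls for bubbles whose relative size has a logarithm of order $-2^m$. The following lemma will make such a run less likely than $2^{-m}$ by an exponential factor.

\begin{lemma}\label{stripes}
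Let $T:=\bigcup_{i\in\Z}[2i,2i+1]$, and let $\theta,\theta'$ be independent uniform angles. There exists $\eta_0>0$ such that, for every $u\in T$, the probability that both $u+\cos\theta$ and $u+\cos\theta+\cos\theta'$ lie within $\eta_0$ of $T$ is at most $0.23$.
\end{lemma}

\begin{proof}
We may assume $u\in[0,1]$. Then
$$
q(u):=\PP(u+\cos\theta\in T)=\frac1\pi\bigl(\arcsin u+\arcsin(1-u)\bigr).
$$
By convexity, $q\le1/2$ on $[0,1]$ and $q\le q(1/4)<0.351$ on $[1/4,3/4]$. The density of $\cos\theta$ is at least $1/\pi$ on $(-1,1)$, so $u+\cos\theta\in[1/4,3/4]$ with probability at least $1/(2\pi)$. Hence both points lie in $T$ with probability at most $1/4-0.149/(2\pi)<0.227$. Enlarging $T$ by $\eta_0$ adds $O(\sqrt{\eta_0})$, uniformly in $u$.
\end{proof}

Let $0<a<1/100$, and define
$$
h(x):=\frac1a\log\frac1{\rho(x)},\qquad\Lambda_n:=\{n\le h<n+1\},\qquad\rho_n:=e^{-an}.
$$
The sets $\Lambda_n$ are the \emph{layers}. Suppose that $|x|\ge1/2$ and $|R/\rho(x)-a|\le2a^2$. Let $y\in S(x,R)$, and let $\theta$ be the angle between $y-x$ and $x$. Taylor's formula gives
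\begin{equation}\label{taylor}
|h(y)-h(x)-\cos\theta|\le C_0a
\end{equation}
with an absolute constant $C_0$. We fix $a$ so small that $2(C_0+1)a\le\min\{\eta_0,1\}$. From now on, constants may depend on $a$.

For $n\ge n_*$, where $n_*$ is sufficiently large, and $j\ge0$, let
$$
m_n:=\lfloor0.95\log_2n\rfloor,\qquad\ell_{n,j}:=\rho_n\,n^{-12(2^{j+1}-1)} .
$$
Then
\begin{equation}\label{square}
\ell_{n,j+1}/\rho_n=n^{-12}(\ell_{n,j}/\rho_n)^2 .
\end{equation}
For $j\le m_n+1$ and $|n'-n|\le2$, we have
\begin{equation}\label{sizes}
\log(\rho_n/\ell_{n,j})\le48\,n^{0.95}\log n,\qquad\tfrac12\le\ell_{n',j}/\ell_{n,j}\le2 .
\end{equation}

A \emph{bubble} is a triple $b=(n,j,p)$ with $n\ge n_*$, $0\le j\le m_n$ and $p\in\ell_{n,j}\Z^2\cap\Lambda_n$. We picture it as the closed disc $\overline B(p,\ell_{n,j+1})$. To each bubble we attach a random radius $R_b$, uniformly distributed on $[a\rho(p),(a+a^2)\rho(p)]$. These radii are independent. The \emph{shell} of $b$ is
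$$
A_b:=\bigl\{x:\ \bigl|\,|x-p|-R_b\bigr|\le n^5\ell_{n,j+1}\bigr\}.
$$
The \emph{color} of the pair $(n,j)$, and of every bubble $(n,j,p)$, is
$$
\chi(n,j):=n+\min\{j,1\}\pmod 2 .
$$

The \emph{$(n,j)$-rule} prescribes a radius at a point $x$ as follows. Let $d(x):=\dist(x,\ell_{n,j}\Z^2)$. If $d(x)>\ell_{n,j+1}$, the radius is the power of $2$ in $(d(x)/4,d(x)/2]$; we call this a \emph{short step}. If $x$ lies in a bubble $b=(n,j,p)$, the radius is $R_b$. Short steps cannot avoid the bubbles for long.

\begin{lemma}\label{catch}
Let $n\ge n_*$ and $j\le m_n$. From any starting point, the expected number of short steps of the $(n,j)$-rule until $d\le\ell_{n,j+1}$ is at most $32n^2$.
\end{lemma}

\begin{proof}
Let $w:=\log(2\ell_{n,j}/d)$. Consider a short step from $x$, and let $p$ be a lattice point nearest to $x$. On the circle of this step,
$$
w\ge\log(2\ell_{n,j}/|\cdot-p|)\ge0 .
$$
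The function in the middle has mean $w(x)$. Its variance is that of $\log|1+\tau e^{i\theta}|$ for some $\tau\in(1/4,1/2]$, hence at least $\tau^2/2\ge1/32$. So each short step increases the expectation of $w^2$ by at least $1/32$. After every short step, $d\ge\ell_{n,j+1}/2$, and hence $w\le n$ by (\ref{sizes}). Optional stopping proves the lemma.
\end{proof}

We now define the \emph{level} $J(x)$ of a point $x\in\Lambda_n$, $n\ge n_*$. Suppose that $x$ lies in exactly one shell, that this shell belongs to a bubble $(n',j',p')$ whose color differs from $n$ modulo $2$, and that $j'<m_n$. Then $J(x):=j'+1$. In all other cases, including $n<n_*$, let $J(x):=0$. The color of $x\in\Lambda_n$ is $\chi(x):=\chi(n,J(x))$.

For $x\in\Lambda_n$, let $r_0(x)$ be the radius prescribed at $x$ by the $(n,J(x))$-rule. If no radius is prescribed, let $r_0(x):=a\rho_n$. For every choice of the radii $R_b$, the function $r_0$ is Borel measurable and takes countably many values. By (\ref{sizes}),
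\begin{equation}\label{r0}
c\,\rho\,\exp\Bigl(-\bigl(\log\tfrac1\rho\bigr)^{0.96}\Bigr)\le r_0\le2a\rho .
\end{equation}

\section{The counterexample}\label{small}

In the next proposition, probability refers to the radii $R_b$ and the walk together.

\begin{proposition}\label{memory}
Let the $r_0$-walk start at a point $y_0$ with $h(y_0)=N+1/2$, where $N$ is an integer. The probability that all its points have color $N$ modulo $2$ tends to $1$ as $N\to\infty$.
\end{proposition}

\begin{proof}
We use the angles which drive the $r_0$-walk to define an auxiliary walk. It carries its level as an extra variable, instead of reading it from its position. We shall show that the two walks coincide with high probability. Throughout, $N$ is large, and $N_k:=N+k$.

\smallskip
\emph{The auxiliary walk.} Stage $k\ge0$ begins at a point $y_k\in\Lambda_{n_k}$ with a level $j_k$, where $j_0:=0$. The walk makes short steps of the $(n_k,j_k)$-rule until it arrives at a point $x_k$ of a bubble $b_k=(n_k,j_k,p_k)$. It then jumps to a point $y_{k+1}\in S(x_k,R_{b_k})$. We put
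$$
j_{k+1}:=\begin{cases}0,&\mbox{if }n_{k+1}\equiv N\pmod2,\\ j_k+1,&\mbox{otherwise}.\end{cases}
$$
Thus $\chi(n_k,j_k)\equiv N$ for all $k$. The walk is stopped in stage $k$ if one of the following happens. The conditions are tested in the given order.
\begin{itemize}
\item[(S1)] $h(y_k)<N/2+ak/200$.
\item[(S2)] $j_k>m_{n_k}$.
\item[(S3)] $k\ge1$, and $y_k$ is within $n_k^5\ell_{n_k,0}=n_k^{-7}\rho_{n_k}$ of $\partial\Lambda_{n_k}$, of one of the points $p_0,\dots,p_{k-1}$, or of one of the shells $A_{b_0},\dots,A_{b_{k-2}}$.
\item[(S4)] No bubble is reached within $n_k^4$ short steps.
\end{itemize}

Suppose that the walk is not stopped in stages $0,\dots,k$. All points visited from $y_k$ to $x_k$, and the point $p_k$, lie within
\begin{equation}\label{move}
2n_k^4\,\ell_{n_k,j_k}\le2n_k^{-8}\rho_{n_k}
\end{equation}
of $y_k$. By (S3), or by the choice of $y_0$, they lie in $\Lambda_{n_k}$, and $b_k$ is different from $b_0,\dots,b_{k-1}$.

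Let $\F_k$ be generated by the auxiliary walk up to the end of the short steps of stage $k$, and by $R_{b_0},\dots,R_{b_{k-1}}$. No other radius has been used so far. So, given $\F_k$, the remaining radii, including $R_{b_k}$, are independent and have their original distributions. By (\ref{taylor}) and (\ref{move}),
\begin{equation}\label{incr}
|h(y_{k+1})-h(y_k)-\cos\theta_k|\le(C_0+1)a,
\end{equation}
where $\theta_k$ is uniformly distributed given $\F_k$. In particular, $|n_{k+1}-n_k|\le2$. Unless (S1) occurs, we therefore have $cN_k\le n_k\le2N_k$.

\smallskip
\emph{The probability of stopping.} By (\ref{drift}) and (\ref{move}),
$$
\EE\bigl(\sqrt{\rho(y_{k+1})}\,\big|\,\F_k\bigr)\le e^{-a^2/400}\sqrt{\rho(y_k)} .
$$
So $\exp(-\frac a2(h(y_k)-ak/200))$, replaced by $0$ in the stages after stopping, is a supermartingale. By Doob's inequality, the walk is stopped by (S1) with probability at most $e^{-aN/4}$.

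Suppose that it is stopped by (S2) in stage $k$, and let $m:=m_{\lfloor cN_k\rfloor}$. Then $y_{k-m},\dots,y_k$ all lie in layers whose parity differs from that of $N$. Apply (\ref{incr}) and Lemma \ref{stripes} to successive pairs of stages. Since $0.95\cdot\frac12\log_2(1/0.23)>1.007$, the probability of this event is at most
$$
0.23^{\lfloor m/2\rfloor}\le CN_k^{-1.007}.
$$

Given $\F_{k-1}$, the point $y_k$ is reached by a jump with uniform angle and with the new radius $R_{b_{k-1}}$. So it has a density bounded by $C\rho(y_{k-1})^{-2}$, supported in a disc of radius $2a\rho(y_{k-1})$. Within this disc, the set described in (S3) is covered by $O(k)$ annuli or discs of width $CN_k^{-7}\rho(y_{k-1})$, which are determined by $\F_{k-1}$. Hence the walk is stopped by (S3) in stage $k$ with probability at most $CN_k^{-6}$.

By Lemma \ref{catch} and Markov's inequality, it is stopped by (S4) in stage $k$ with probability at most $CN_k^{-2}$.

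\smallskip
\emph{Other shells.} Consider the following event, which is not used for stopping.
\begin{itemize}
\item[(E$_k$)] Stage $k$ is completed, and one of the points visited from $y_k$ to $x_k$ lies in a shell $A_b$ with $b\notin\{b_0,\dots,b_{k-1}\}$.
\end{itemize}
We condition on $\F_k$, write $n:=n_k$, and fix one of these at most $n^4+1$ points, $x$. It can lie in the shell of $b=(n',j,p)$ only if $|n'-n|\le2$ and $|x-p|\le2a\rho(x)$. For given $(n',j)$, there are at most $C(\rho_{n'}/\ell_{n',j})^2$ such bubbles. For each unused one, $x\in A_b$ has probability at most $Cn^5\ell_{n',j+1}/\rho_{n'}$. By (\ref{square}), the product of these two bounds is at most $Cn^{-7}$. There are $O(\log n)$ pairs $(n',j)$. Thus $\PP(\mathrm E_k)\le CN_k^{-2}$.

Altogether, the probability that the walk is ever stopped, or that some (E$_k$) occurs, is at most
$$
e^{-aN/4}+C\sum\nolimits_{k\ge0}(N+k)^{-1.007},
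$$
and this tends to $0$.

\smallskip
\emph{The two walks coincide.} Suppose that none of these events occurs. Let $x$ be a point visited from $y_k$ to $x_k$. We know that $x\in\Lambda_{n_k}$, and we claim that $J(x)=j_k$. By (S3), (\ref{move}) and the absence of (E$_k$), the only shell which can contain $x$ is $A_{b_{k-1}}$; for $k=0$ there is none. The color of $b_{k-1}$ is $N$ modulo $2$.

If $j_k=0$, then $n_k\equiv N$, and so $J(x)=0$.

If $j_k\ge1$, then $n_k\not\equiv N$ and $j_k=j_{k-1}+1\le m_{n_k}$. Write $n':=n_{k-1}$. Since $|x_{k-1}-p_{k-1}|\le\ell_{n',j_k}$, the estimates (\ref{move}) and (\ref{sizes}) give
$$
\bigl|\,|x-p_{k-1}|-R_{b_{k-1}}\bigr|\le\ell_{n',j_k}+2n_k^4\ell_{n_k,j_k}\le n'^5\ell_{n',j_k}.
$$
So $x\in A_{b_{k-1}}$ and $J(x)=j_k$.

Thus the auxiliary walk always uses the radius $r_0$. It coincides with the $r_0$-walk, and all its points have color $N$ modulo $2$.
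\end{proof}

\begin{proof}[Proof of Theorem \ref{negative}]
Let $N$ be even and large. Choose $y,y'$ on the positive real axis with $h(y)=N+1/2$ and $h(y')=N+3/2$. By Proposition \ref{memory} and Fubini's theorem, we can fix the radii $R_b$ so that the following holds. With probability at least $0.95$, the $r_0$-walk from $y$ has color $0$ forever. With probability at least $0.95$, the $r_0$-walk from $y'$ has color $1$ forever.

Let $\nu(E)$ be the sum of the expected numbers of visits of these two walks to $E$. For each of them, $|X_k|^2-\sum_{j<k}r_0(X_j)^2$ is a martingale. So $\int r_0^2\,d\nu\le2$, and $\nu$ is finite on compact subsets of $U$, by (\ref{r0}).

Since $r_0$ takes only countably many values, there is a locally finite family of disjoint compact sets $L_i\subset U$ such that $r_0$ has a constant value $t_i$ on $L_i$ and $\nu(U\setminus\bigcup L_i)<0.05$. Choose smooth functions $0\le\psi_i\le1$, equal to $1$ on $L_i$, whose supports form a locally finite family of small disjoint neighborhoods of the $L_i$. Put
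$$
r(x):=\sum\nolimits_it_i\psi_i(x)+\Bigl(1-\sum\nolimits_i\psi_i(x)\Bigr)\,\frac a2\,(1-|x|^2).
$$
Then $r\in C^\infty(U)$. If the neighborhoods are small enough, (\ref{r0}) implies (\ref{rbound}). Starting from $y$ or from $y'$, the $r$-walk and the $r_0$-walk, driven by the same angles, coincide with probability at least $0.95$.

For the $r$-walk $(X_k)$, define
$$
f(x):=\PP_x\bigl(\chi(X_k)=0\mbox{ for all sufficiently large }k\bigr),\qquad x\in U.
$$
Then $0\le f\le1$, and $f$ is Borel measurable and $r$-median, by the Markov property. By Corollary \ref{smooth}, $f\in C^\infty(U)$. Moreover, $f(y)\ge0.9$ and $f(y')\le0.1$, while $|y-y'|\le a\rho(y)$. If $f$ were harmonic, Harnack's inequality would give $f(y')\ge\frac{1-a}{1+a}f(y)$. So $f$ is not harmonic.
\end{proof}

\section{Result for arbitrary bounded open sets}\label{general}

Our criterion does not involve the shape of $U$. If the circles keep a proportional distance from the boundary, it yields the following.

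\begin{theorem}
Let $U$ be a bounded open set in $\R^2$, let $\rho:=\dist(\cdot,\R^2\setminus U)$, and let $r$ be a Borel function on $U$ with $\ve\rho\le r\le(1-\ve)\rho$ for some $\ve>0$. Then every bounded Borel $r$-median function $f$ on $U$ is harmonic.
\end{theorem}

\begin{proof}
Define $v$, the walks $(X_k)$ and $(Y_k)$, and their limits $F$ and $F'$ as in Section \ref{large}. Since $\EE\sum r(X_k)^2<\infty$, we again have $T_k\uparrow\zeta$, and similarly for the second walk. For large $k$, the time $T_k$ falls into a step of the second walk, starting at $Y_{m(k)}$ say, and $m(k)\to\infty$. The closed discs used by the two walks at $X_k$ and at $Y_{m(k)}$ intersect.

So $F=F'$, and hence the theorem, follows from this analogue of Proposition \ref{close}: if $\overline B(x_i,r(x_i))$ meets $\overline B(y_i,r(y_i))$ for every $i$, and if $v(x_i)\to0$ and $v(y_i)\to0$, then $f(x_i)-f(y_i)\to0$.

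Suppose that this fails. Normalize by similarities so that $x_i=0$ and $\rho(x_i)=1$. Along a subsequence, the distance functions converge locally uniformly to a $1$-Lipschitz function $\rho_\infty$. Let $H$ be the component of $\{\rho_\infty>0\}$ containing $0$. We may assume that $y_i$ converges, and its limit lies in $H$ because the two discs intersect. At each fixed time, the positions and radii of the walks remain bounded, and the radii are bounded away from $0$.

The argument for Proposition \ref{close} now gives non-empty families $\A$ and $\A'$ of circles in $H$ having properties (1) and (2). Their members $(x,t)$ satisfy
$$
\ve\rho_\infty(x)\le t\le(1-\ve)\rho_\infty(x).
$$
All this remains true if we replace the families by their closures in $H\times(0,\infty)$.

Fix the center $z_0$ of one of the circles. If the closed disc of a member $(x,t)$ contains $z_0$, then $\rho_\infty(z_0)/2\le\rho_\infty(x)\le\rho_\infty(z_0)/\ve$. So these members form a compact set, and one of them has maximal radius. Let $D$ be its open disc; we may assume that it belongs to $\A$.

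Take $p\in\partial D$, and a path in $H$ from a center of $\A'$ to $p$. As long as $p$ is not inside the current circle of $\A'$, pass to a circle of $\A'$ centered at the last point where the path meets the current one. This is possible by (2). The radii are bounded below along the path, so after finitely many steps we reach a circle of $\A'$ whose open disc $D'$ contains $p$.

Then $D'$ meets both $D$ and the exterior of $D$. By (1), $D'$ properly contains $D$. This contradicts the maximality of the radius of $D$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{Ak} J.\,R.~Akeroyd. Champagne subregions of the disk whose bubbles carry harmonic measure. \emph{Math. Ann.} 323 (2002), 267--279.

\bibitem{Ba1} J.\,R.~Baxter. Restricted mean values and harmonic functions. \emph{Trans. Amer. Math. Soc.} 167 (1972), 451--463.

\bibitem{Ba2} J.\,R.~Baxter. Harmonic functions and mass cancellation. \emph{Trans. Amer. Math. Soc.} 245 (1978), 375--384.

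\bibitem{BD} K.~Biswas and U.~Dewan. Restricted mean value property on Riemannian manifolds. arXiv:2307.05215.

\bibitem{Bo} J.~Bourgain. Averages in the plane over convex curves and maximal operators. \emph{J. Anal. Math.} 47 (1986), 69--85.

\bibitem{Fe} P.\,C.~Fenton. On sufficient conditions for harmonicity. \emph{Trans. Amer. Math. Soc.} 253 (1979), 139--147.

\bibitem{GG} S.\,J.~Gardiner and M.~Ghergu. Champagne subregions of the unit ball with unavoidable bubbles. \emph{Ann. Acad. Sci. Fenn. Math.} 35 (2010), 321--329.

\bibitem{GWZ} L.~Guth, H.~Wang and R.~Zhang. A sharp square function estimate for the cone in $\R^3$. \emph{Ann. of Math.} 192 (2020), 551--581.

\bibitem{H} W.~Hansen. Littlewood's one-circle problem, revisited. \emph{Expo. Math.} 26 (2008), 365--374.

\bibitem{HN1} W.~Hansen and N.~Nadirashvili. A converse to the mean value theorem on harmonic functions. \emph{Acta Math.} 171 (1993), 139--163.

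\bibitem{HN2} W.~Hansen and N.~Nadirashvili. Littlewood's one circle problem. \emph{J. London Math. Soc.} (2) 50 (1994), 349--360.

\bibitem{HN3} W.~Hansen and N.~Nadirashvili. Harmonic functions and averages on shells. \emph{J. Anal. Math.} 84 (2001), 231--241.

\bibitem{HNe1} W.~Hansen and I.~Netuka. Champagne subregions with unavoidable bubbles. arXiv:1206.1514.

\bibitem{HNe2} W.~Hansen and I.~Netuka. Champagne subdomains with unavoidable bubbles. \emph{Adv. Math.} 244 (2013), 106--116.

\bibitem{HL} W.\,K.~Hayman and E.\,F.~Lingham. \emph{Research Problems in Function Theory}. Springer, 2019.

\bibitem{He} D.~Heath. Functions possessing restricted mean value properties. \emph{Proc. Amer. Math. Soc.} 41 (1973), 588--595.

\bibitem{Ku} N.~Kuznetsov. Mean value properties of harmonic functions and related topics (a survey). arXiv:1904.08312.

\bibitem{Li} J.\,E.~Littlewood. \emph{Some Problems in Real and Complex Analysis}. Heath, Lexington, 1968.

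\bibitem{Ma} J.\,M.~Marstrand. Packing circles in the plane. \emph{Proc. London Math. Soc.} (3) 55 (1987), 37--58.

\bibitem{MSS} G.~Mockenhaupt, A.~Seeger and C.\,D.~Sogge. Wave front sets, local smoothing and Bourgain's circular maximal theorem. \emph{Ann. of Math.} 136 (1992), 207--218.

\bibitem{Pr} J.~Pres. Champagne subregions of the unit disc. arXiv:1101.1554.

\bibitem{Ve} W.\,A.~Veech. A zero-one law for a class of random walks and a converse to Gauss' mean value theorem. \emph{Ann. of Math.} 97 (1973), 189--216.

\bibitem{Wo} T.~Wolff. Local smoothing type estimates on $L^p$ for large $p$. \emph{Geom. Funct. Anal.} 10 (2000), 1237--1288.

\end{thebibliography}

\end{document}
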